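# A Linear Bound for the Singularities of Locally Smoothable Stable Surfaces and its Application to the Growth of their Indices

Claude

*Autonomous unpublished manuscript*

**Abstract.** We bound the resolution graph of every singular point of a stable surface by an explicit linear function of $K^2$, assuming only that the semi log terminal points of the surface are $\mathbf Q$-Gorenstein smoothable. The surface may be reducible or rational and may have any number of singular points. The bound therefore applies to every stable limit of surfaces of general type. As an application, we determine how the Cartier index grows in this class: the largest local index is $2^{\Theta(K^2)}$ and the largest global index is $2^{\Theta((K^2)^2)}$.

**Contents**

1. Introduction
2. Arms of singular points
3. A model with bounded Picard number
4. Blow-ups over the model
5. Proof of the linear bound
6. The number of components of a smoothable surface
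7. Surfaces with large index

## 1 Introduction

Kollár and Shepherd-Barron [KSB] introduced stable surfaces in order to compactify the moduli spaces of surfaces of general type. By Alexeev's boundedness theorem [A], only finitely many types of singularities occur once $K^2$ is fixed. Kollár asked for an explicit description of this finite list (see the introduction of [RU]). The argument of Alexeev and Mori [AM] is effective, but its bounds are far larger than the known examples.

Better estimates have been found for normal surfaces with T-singularities. Y. Lee [Le] bounded the length of a Wahl singularity by $400(K^2)^4$ when the resolution is of general type. Linear bounds were proved by Rana and Urzúa [RU] for non-rational surfaces with one T-singularity, and by Evans and Smith [ES] for Wahl singularities when $p_g>0$. Figueroa, Rana and Urzúa [FRU] treated non-rational surfaces with many T-singularities. These results do not give a bound in terms of $K^2$ for rational surfaces, and they do not apply to non-normal surfaces or to strictly log canonical points. We treat all these cases together.

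**Definition 1.1.** A *stable surface* is a connected projective complex surface $W$ with semi log canonical singularities and $K_W$ ample. It is *of class T* if each of its singular semi log terminal points is one of the following, where $d\ge1$, $0<a<n$ and $(a,n)=1$.

- (0) A Du Val point, a normal crossing point or a pinch point.
- (1) A *T-point* $\frac1{dn^2}(1,dna-1)$.
- (2) An *orbifold double point* $(xy=0)\subset\frac1n(1,-1,a)$.

The points in (1) and (2) are called *special*. At such a point $K_W$ has index $n$. We call $W$ *smoothable* if it is the central fibre of a one-parameter $\mathbf Q$-Gorenstein family whose general fibre has only Du Val singularities.

**Remark 1.1.** The list above is that of the $\mathbf Q$-Gorenstein smoothable semi log terminal singularities ([KSB], 3.10, 4.23, 5.2; see also [H], §6). Hence smoothable stable surfaces are of class T. So are all Gorenstein stable surfaces, and all normal stable surfaces with T-singularities. No condition is imposed on the points which are not semi log terminal.

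**Definition 1.2.** Let $\nu:S\to W$ be the normalization and $X\to S$ the minimal resolution. The *size* of a point $w\in W$ is
$$|w|:=\operatorname{Card}\nu^{-1}(w)+\sum_C(-C^2),$$
where $C$ runs over the curves on $X$ which are contracted to $w$.

The size bounds the number of branches, the number of exceptional curves and all their self-intersections. Let $m(W)$ be the number of irreducible components of $W$. Our main result is the following.

**Theorem 1.1.** *Let $W$ be a stable surface of class T. Then for every $w\in W$,*
$$|w|\le 10^7\,(K_W^2+m(W)),\qquad \log_2\operatorname{ind}_w(K_W)\le 10^7\,(K_W^2+m(W)).$$

**Corollary 1.1.** *Every point of a stable surface of class T satisfies $|w|\le 2\cdot10^{10}(K_W^2+1)$. If $W$ is smoothable, then $m(W)\le12\chi(\mathcal O_W)-K_W^2$ and $|w|\le 1.2\cdot10^8\,\chi(\mathcal O_W)$.*

The constants are crude, but the orders of growth are exact.

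**Theorem 1.2.** *Let $s(x)$, $i(x)$ and $I(x)$ be the largest size, the largest local index and the largest global index among stable surfaces of class T with $K^2\le x$. For large $x$, each of*
$$\frac{s(x)}{x},\qquad\frac{\log i(x)}{x},\qquad\frac{\log I(x)}{x^2}$$
*lies between two positive absolute constants.*

Outside class T, the index can be doubly exponential in $K^2$, even when $K^2$ is an integer (Example 7.2). For smoothable surfaces the linear order of the size is still optimal, by the degenerations of Horikawa surfaces in [LP]. The examples used for Theorem 1.2 are only claimed to be locally smoothable, so we leave the following open.

**Problem 1.1.** Determine the growth of the local and global indices for smoothable stable surfaces.

**Remark 1.2.** Where they apply, the bounds of [RU], [ES] and [FRU] have much better constants than ours. The following ideas come from earlier work.

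1. Passing to a bounded model, over which only toric blow-ups remain to be controlled, is the strategy of [A] and [AM].
2. The comparison of the number of blow-ups with the canonical degree of the exceptional curves is used in [RU] and [ES].
3. The first assertion of Lemma 4.2 is close to the result of [FRU], §2, that the centres of adjacent T-chains cannot be contracted.

The new step is the count in §5. It compares the duality of continued fractions at a special point with the duality across a $(-1)$-curve. The first preserves a certain weight, and the second strictly decreases it.

In §2 we describe the special points. In §3 we contract each component to a surface of bounded Picard number, and in §4 we study this contraction. Theorem 1.1 is proved in §5, Corollary 1.1 in §6 and Theorem 1.2 in §7.

### Notation and Conventions

Let $D\subset S$ be the conductor. The pair $(S,D)$ is log canonical, and $w$ is *semi log terminal* if this pair is purely log terminal over $w$. We also write $D$ for its strict transform on $X$.

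- $H=K_X+\Delta$ is the pull-back of $K_W$, and $B:=\operatorname{Supp}\Delta$.
- $\ell(C):=1-\operatorname{mult}_C\Delta\in[0,1]$ is the log discrepancy of a curve $C\subset X$.
- A curve is *exceptional* if it is contracted by $X\to S$, that is, if $H\cdot C=0$.
- $[a_1,\dots,a_s]$ denotes a Hirzebruch–Jung continued fraction, and also a chain of rational curves with self-intersections $-a_i$.
- $y_+:=\max(y,0)$.

We use the following standard facts ([KM], Theorems 4.7 and 4.15; [KSB], Theorem 4.24).

**(a)** $B$ has only ordinary nodes, and $H\cdot C>0$ for every $(-1)$-curve $C$. The exceptional curves not in $B$ are those over Du Val points of $W$.

**(b)** An exceptional curve with $\ell(C)>0$ is smooth and rational, and $\ell(C)\cdot(-C^2)\le2$. This follows from $H\cdot C=0$ and adjunction. In particular, a component of $\Delta$ with coefficient less than $1/3$ is an exceptional $(-2)$-curve.

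**(c)** If $W$ is of class T, the index at a non-special point is $1,2,3,4$ or $6$.

**(d)** Suppose a normal strictly log canonical point is resolved by a tree of rational curves. Its curves with $\ell>0$ form chains, each containing one tip of the tree. The determinants of these chains are $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$ or $(2,3,6)$. On a chain of determinant $j$ we have $\ell\in\frac1j\mathbf Z$.

In §§2–5, $W$ is of class T.

## 2 Arms of singular points

Let $0<a<n$ be coprime and write $n/a=[a_1,\dots,a_s]$. Define
$$r_0=n,\qquad r_1=a,\qquad r_{i+1}=a_ir_i-r_{i-1}.$$
Then $r_0>r_1>\dots>r_s=1$ and $r_{s+1}=0$. Define $s'$, $a'_j$, $r'_j$ in the same way from $n/(n-a)$. We need Riemenschneider's duality [R] in the following form.

**Lemma 2.1.** *The list of differences $r'_j-r'_{j+1}$ $(1\le j<s')$ consists of the numbers $r_i$ $(1\le i\le s)$, each repeated $a_i-2$ times. The same holds with the two fractions exchanged. In particular $\sum(a_i-2)=s'-1$. Moreover $n\le2^{s+s'-1}$.*

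*Proof.* Start from the pair $(a,n-a)$ and repeatedly subtract the smaller entry from the larger one, until $(1,1)$ is reached.

Suppose the pair is $(r_i,r_{i-1}-r_i)$, as it is at the start for $i=1$. The second entry is then reduced by $r_i$ exactly $a_i-2$ times, which gives $(r_i,r_i-r_{i+1})$. If $i=s$, this is $(1,1)$. Otherwise the next pair is $(r_{i+1},r_i-r_{i+1})$.

Thus the first entry runs through $r_1,\dots,r_s$. By symmetry the second runs through $r'_1,\dots,r'_{s'}$, and the first assertion follows. There are $s+s'-2$ steps, and reversing a step at most doubles the sum of the entries. ∎

The T-point $\frac1{dn^2}(1,dna-1)$ is resolved by the chain
$$[a_1,\dots,a_{s-1},\,a_s+a'_{s'},\,a'_{s'-1},\dots,a'_1]\qquad(d=1),$$
$$[a_1,\dots,a_{s-1},\,a_s+1,\,2,\dots,2,\,a'_{s'}+1,\,a'_{s'-1},\dots,a'_1]\qquad(d\ge2),$$
with $d-2$ entries $2$ in the middle ([KSB], 3.11). The orbifold double point in Definition 1.1 has two preimages in $S$. They are resolved by $[a_1,\dots,a_s]$ and $[a'_1,\dots,a'_{s'}]$, and in each chain $D$ meets the last curve.

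**Definition 2.1.** In either case, the curves corresponding to $a_1,\dots,a_s$ form an *arm* $(C_1,\dots,C_s)$. Those corresponding to $a'_1,\dots,a'_{s'}$ form its *dual arm* $(C'_1,\dots,C'_{s'})$. An *arm curve* is a curve belonging to some arm. For an arm curve $C$, let $\sigma(C)$ be the sum of the corresponding numbers $a_i-2$ over the arms containing $C$.

Two distinct arms have no common curve, except that $C_s=C'_{s'}$ for a T-point with $d=1$. Always $\sigma(C)\le K_X\cdot C$. Solving the equations $H\cdot C=0$, we get
$$\ell(C_i)=\frac{r_i}{n},\qquad\ell(C'_j)=\frac{r'_j}{n},\qquad\ell(C_1)+\ell(C'_1)=1,\tag{2.1}$$
and $\ell=1/n$ on the middle curves of a T-chain.

## 3 A model with bounded Picard number

In §3 and §4 we fix one component of $S$, and $X,H,\Delta,B,D$ refer to this component. Put
$$v:=H^2,\qquad t:=\max\big(4,\sqrt{44/v}\,\big),\qquad u:=t^2v=\max(16v,44).$$

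**Lemma 3.1.** *Let $L\not\equiv0$ be a nef integral divisor on $X$ with $K_X\cdot L\ge-2$. Then $tH\cdot L\ge2$.*

*Proof.* Suppose that $L\cdot C>0$ for a component $C$ of $B$ with $\ell(C)>1/6$. Then $C$ is exceptional, and $b:=-C^2\le11$ by (b). We have $(L+C/b)^2\ge1/11$ and $H\cdot(L+C/b)=H\cdot L$. The Hodge index theorem gives $H\cdot L\ge\sqrt{v/11}\ge2/t$.

Otherwise $H\cdot L\ge K_X\cdot L+\frac56B\cdot L$, and we may assume $K_X\cdot L=-j$ with $0\le j\le2$. As $H$ is nef and big, $0<H\cdot L\le-j+B\cdot L$. Hence $B\cdot L\ge j+1$, and $H\cdot L\ge(5-j)/6\ge1/2\ge 2/t$. ∎

**Lemma 3.2.**

1. *$K_X+tH$ is pseudo-effective.*
2. *$p_g(X)\le u/5$.*
3. *$D$ has at most $\frac{105}{8}u$ irreducible components, and the different on the normalization of $D$ has degree at most $27u$.*

*Proof.* (1) Since $H$ is nef, each birational step of the minimal model program for $K_X+tH$ contracts a $(-1)$-curve. If $K_X+tH$ is not pseudo-effective, we reach a ruled surface or $\mathbf P^2$. The pull-back $L$ of a fibre or a line then satisfies $(K_X+tH)\cdot L<0$. For a fibre this contradicts Lemma 3.1. For a line it contradicts $tH\cdot L\ge t\sqrt v>3$.

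(2) We may assume $p_g\ge2$. Let $G$ be the moving part of $|K_X|$. It is nef and $H-G$ is pseudo-effective, so $G^2\le G\cdot H\le v$. If $|G|$ is not composed with a pencil, then $p_g\le G^2+2\le u/16+2$. Otherwise $G\equiv jL$ with $j\ge p_g-1$, $L$ nef and $K_X\cdot L\ge0$. Lemma 3.1 then gives $j\le tv/2\le u/8$. In both cases $p_g\le u/5$, because $u\ge44$.

(3) By (1),
$$H\cdot D=H\cdot(H-K_X)\le(1+t)v\le\tfrac5{16}u.$$
By adjunction, the degree of $H$ on a component of $D$ of geometric genus $h$ has the form $2h-2+\sum(1-1/n_i)$ with $n_i\in\mathbf N\cup\{\infty\}$. A positive number of this form is at least $1/42$. So there are at most $42\,H\cdot D$ components, and the different has degree at most $85\,H\cdot D$. ∎

Run the minimal model program for $K_X+2tH$. By Lemma 3.2 it gives a birational morphism $\pi:X\to X_0$ onto a smooth surface. Let $K_0,H_0,\Delta_0,B_0$ be the images of $K_X,H,\Delta,B$, and put
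$$M:=tH_0,\qquad P:=K_0+2M.$$
Both $M$ and $P$ are nef, and $P-M$ is pseudo-effective.

**Lemma 3.3.** *The following hold, where the sums run over the components $C$ of $B_0$.*

1. *$u\le M^2\le M\cdot P\le\frac94u$, $\ -K_0^2\le\frac{11}4u$ and $\rho(X_0)\le5u$.*
2. *$M\cdot\Delta_0\le\frac54M^2\le\frac{45}{16}u$.*
3. *$\sum(-K_0\cdot C)_+\le62u$ and $\sum(K_0\cdot C)_+\le27u$.*

*Proof.* (1) We have $H_0^2\ge H^2$, so $u\le M^2\le M\cdot P\le P^2$. The divisor $K_X+2tH-\pi^*P$ is effective and $K_X\cdot H\le v$. Hence $M\cdot P\le t(2t+1)v\le\frac94u$. It follows that
$$K_0^2=P^2-4M\cdot P+4M^2\ge-3M\cdot P+4u\ge-\tfrac{11}4u.$$
Noether's formula and Lemma 3.2 give $\rho(X_0)\le10+10p_g-K_0^2\le5u$.

(2) We have $M\cdot\Delta_0=M^2/t-M\cdot K_0$, and $-M\cdot K_0\le M^2$.

(3) Since $P$ is nef, $-K_0\cdot C\le2M\cdot C$. So the components with coefficient at least $1/3$ contribute at most $6M\cdot\Delta_0\le17u$ to the first sum.

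Let $C_1,\dots,C_j$ be the other components. Their strict transforms are exceptional $(-2)$-curves. The negative of their intersection matrix is a Cartan matrix of finite type, so its eigenvalues lie in $(0,4)$. Write $\pi^*M=M'+M''$, with $M'$ in the span of these curves and $M''$ orthogonal to them. Then
$$-M'^2\ge\tfrac14\sum(M\cdot C_i)^2,\qquad M''^2\le\frac{(H\cdot M'')^2}{v}=\frac{(M^2)^2}{u}.$$
Therefore $\sum(2M\cdot C_i)^2\le16\big((M^2)^2/u-M^2\big)\le45u$. If the integer $K_0\cdot C_i$ is negative, then $-K_0\cdot C_i\le(2M\cdot C_i)^2$. This proves the first estimate.

A component with $K_0\cdot C>0$ is not a $(-2)$-curve on $X$, so its coefficient is at least $1/3$. Hence
$$\tfrac13\sum(K_0\cdot C)_+\le K_0\cdot\Delta_0+2M\cdot\Delta_0.$$
By (1), $K_0\cdot\Delta_0=(M\cdot P-2M^2)/t-K_0^2\le3u$. The second estimate now follows from (2). ∎

**Proposition 3.1.** *$B_0$ has at most $100u$ irreducible components.*

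*Proof.* At most $62u$ components have $K_0\cdot C<0$. We divide the others into three groups.

(i) *The coefficient is less than $1/3$.* The strict transform is a $(-2)$-curve and $K_0\cdot C\ge0$, so $\pi$ blows up no point of $C$. These curves have a negative definite intersection matrix on $X_0$. There are at most $\rho(X_0)\le5u$ of them.

(ii) *The coefficient is at least $1/3$ and $C^2\ge0$.* Lemma 3.1, applied to $\pi^*C$, gives $M\cdot C\ge2$. There are at most $\frac32M\cdot\Delta_0\le5u$ of these.

(iii) *The coefficient is at least $1/3$ and $C^2<0$.* Let $y$ be the number of these curves and $\Lambda$ their sum. Then $M\cdot\Lambda\le\frac{15}4M^2$, so $\Lambda^2\le32u$ by the Hodge index theorem. At most $\rho(X_0)\le5u$ of the curves are pairwise disjoint. By Turán's theorem, at least $\frac12y\big(\frac y{5u}-1\big)$ pairs of them meet. Since $C^2\ge-2-K_0\cdot C$, we obtain
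$$32u\ge\Lambda^2\ge\frac{y^2}{5u}-3y-27u.$$
Hence $y\le27u$.

The total is at most $99u$. ∎

## 4 Blow-ups over the model

Factor $\pi$ into point blow-ups $X_{k+1}\to X_k$. Let $H_k,\Delta_k,B_k$ be the images of $H,\Delta,B$ on $X_k$. Let $z_k\in X_k$ be the centre, $E_k\subset X_{k+1}$ the new curve and $\mu_k:=\operatorname{mult}_{z_k}B_k$. Put $\varepsilon_k:=1$ if $E_k\subset B_{k+1}$ and $\varepsilon_k:=0$ otherwise. Finally put
$$\delta_k:=\mu_k-\varepsilon_k-1,\qquad\delta:=\sum_k\delta_k.$$

**Lemma 4.1.** *Every centre $z_k$ is a singular point of $B_k$. Hence $\delta_k\ge0$, and $\delta_k\ge1$ if $\varepsilon_k=0$. Moreover*
$$K_X\cdot(K_X+B)=K_0\cdot(K_0+B_0)+\delta.\tag{4.1}$$

*Proof.* The total transform of $E_k$ on $X$ contains a $(-1)$-curve. By (a),
$$0<H_{k+1}\cdot E_k=\operatorname{mult}_{z_k}\Delta_k-1-\operatorname{mult}_{E_k}\Delta_{k+1}.$$
Thus $\mu_k\ge2$. Each blow-up lowers $K^2$ by $1$ and raises $K\cdot B$ by $\mu_k-\varepsilon_k$, which gives (4.1). ∎

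### 4.1 Nodal blow-ups

Call a blow-up *nodal* if $z_k$ is an ordinary node of $B_k$. By Lemma 4.1, all blow-ups lying over a nodal one are nodal. We may therefore perform the non-nodal ones first, and factor $\pi$ as $X\to Z\to X_0$.

**Definition 4.1.** A component of $B$ is *thin* if it is contracted by $X\to Z$. Otherwise it is an *axis*.

Each non-trivial fibre of $X\to Z$ is a chain, obtained by toric blow-ups over a node of the image of $B$. The two branches of the node lie on axes $E$ and $E'$, which may coincide.

**Lemma 4.2.** *Such a fibre contains exactly one curve $\Gamma$ not in $B$, and its other curves are exceptional. Write the chain, together with the two branches, as*
$$E=U_{k+1},\ U_k,\ \dots,\ U_1,\ \Gamma,\ U'_1,\ \dots,\ U'_{k'},\ U'_{k'+1}=E'.$$
*There is a map $\tau$ sending each thin curve to a curve on the other side of $\Gamma$, for which the following statements and their mirror images hold.*

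1. *$\ell(U_1)+\ell(U'_1)<1$.*
2. *$\ell(U_i)-\ell(U_{i+1})>\ell(\tau U_i)\ge0$ for $1\le i\le k$.*
3. *A thin curve $C$ has exactly $K_X\cdot C$ preimages under $\tau$.*
4. *Let $\beta$ be the number of blow-ups on the branch $E'$. Exactly $\beta-1$ of the curves $U_i$ are sent to $E'$. If $k'\ge1$, then $\beta\,\ell(E')<\ell(U'_{k'})$.*

*Proof.* Identify the curves of the chain with primitive vectors in the first quadrant, with $E=(1,0)$ and $E'=(0,1)$. Extend $\ell$ linearly on each cone of this fan. If a curve $C$ in the fibre has neighbours $C_\pm$ and $C^2=-b$, then
$$C_-+C_+=bC,\qquad H\cdot C=b\,\ell(C)-\ell(C_-)-\ell(C_+).$$
So $\ell$ is concave, and it bends exactly at the non-exceptional curves.

The fibre contains a $(-1)$-curve, so $\ell$ is not identically zero. By concavity it is positive in the open quadrant. Hence the thin curves are not in $D$, and are exceptional. In particular no $(-1)$-curve of the fibre is in $B$. Conversely, by Lemma 4.1, a curve of the fibre which is not in $B$ is never blown up, so it is a $(-1)$-curve.

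Suppose there are two such curves. Choose consecutive ones, with vectors $v_1,v_2$. They are not adjacent, since the fibre is negative definite. The chain between them is a connected component of $B$ on which $\ell>0$. It therefore resolves a T-point $\frac1{dn^2}(1,dna-1)$, whose cone is spanned by $v_1$ and $v_2$.

Let $\lambda$ be the linear form equal to $\ell$ on this cone. Then $\lambda(v_1)=\lambda(v_2)=1$, and $\lambda(\mathbf Z^2)=\frac1n\mathbf Z$ by (2.1). As $|\det(v_1,v_2)|=dn^2$, the segment $v_1v_2$ has lattice length $dn$. Since $\ell$ bends at $v_1$ and $v_2$, we have $\lambda(E)>\ell(E)\ge0$ and $\lambda(E')>\ell(E')\ge0$. Thus
$$n\lambda(x,y)=px+qy,\qquad v_1-v_2=\pm dn\,(q,-p)$$
for coprime integers $p,q\ge1$. But $v_1$ and $v_2$ are solutions of $px+qy=n$ in positive integers, so their first coordinates differ by less than $n$. This is a contradiction, and $\Gamma$ is unique.

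Assertion (1) is the inequality $H\cdot\Gamma>0$.

As $\Gamma$ is the only $(-1)$-curve of the fibre, each blow-up subdivides the current cone containing $\Gamma$. When $U_i$ is created, this cone is spanned by $U_{i+1}$ and a vector on the other side of $\Gamma$. We define $\tau U_i$ to be that vector, so $U_i=U_{i+1}+\tau U_i$. Let $\lambda$ now be the linear form equal to $\ell$ between $E$ and $\Gamma$. Since $\ell$ bends at $\Gamma$, we have $\lambda(\tau U_i)>\ell(\tau U_i)$. This is (2).

Consider the curves created by blowing up a point of $U'_j$. The last one is its neighbour in the direction of $\Gamma$. All the earlier ones end up on the other side of $\Gamma$, and they are its preimages under $\tau$. This proves (3) and the first part of (4).

If $k'\ge1$, then $U'_{k'}=E+\beta E'$. The linear form $\lambda'$ equal to $\ell$ between $\Gamma$ and $E'$ satisfies
$$0\le\ell(E)<\lambda'(E)=\ell(U'_{k'})-\beta\,\ell(E').$$
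This completes the proof of (4). ∎

Let $g$ be the number of non-trivial fibres of $X\to Z$. We regard $\tau$ as a single map from the thin curves to the components of $B$. For an axis $C$, let $\gamma(C)$ be the number of its branches at the $g$ blown-up nodes. By Lemma 4.2 (4),
$$K_X\cdot C=K_Z\cdot C+\gamma(C)+\operatorname{Card}\tau^{-1}(C),\qquad\sum_{C\ \text{axis}}\gamma(C)=2g.\tag{4.2}$$

### 4.2 Non-nodal blow-ups

Let $c$ be the number of connected components of $B$. Let $N$ be the number of exceptional curves which are not thin. Put
$$\kappa:=\sum_{C\ \text{axis}}(K_Z\cdot C)_+,\qquad\Phi:=\kappa+12g.$$

**Proposition 4.1.** *We have $c\le640u$, $N\le1300u$ and $\Phi\le10^4u$.*

*Proof.* *Step 1: $\delta\le c+79u$.* Write $K_X+B=H+Q$, where $Q=\sum_{C\subset B}\ell(C)C$ is exceptional. Then
$$K_X\cdot(K_X+B)=v+\sum_{B'}\big(Q_{B'}^2+2-2p_a(B')\big),$$
where $B'$ runs over the connected components of $B$ and $Q_{B'}$ is the part of $Q$ on $B'$. Every term is at most $2$.

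We claim that the term is at most $1$ if $B'$ contains no component of $D$. This is clear if $p_a(B')\ge1$. Otherwise $B'$ is a tree of rational curves, and
$$Q_{B'}^2=(K_X+B)\cdot Q_{B'}=\sum_{C\subset B'}\ell(C)\big((B-C)\cdot C-2\big).$$
This equals $-1$ for a T-point by (2.1), and is at most $-1$ for a strictly log canonical point by (d).

Lemma 3.2 (3) now gives $K_X\cdot(K_X+B)\le c+14u$. Step 1 follows from (4.1) and Lemma 3.3.

*Step 2: the number $n_1$ of non-nodal blow-ups with $\varepsilon_k=1$ is at most $537u$.* Let $c_k$ be the number of connected components of $B_k$, and put
$$\omega_k:=\delta_k-(c_{k+1}-c_k).$$
If $\varepsilon_k=1$, then $c_{k+1}=c_k$. If $\varepsilon_k=0$ and $B_k$ has $j$ tangent directions at $z_k$, then $c_{k+1}-c_k\le j-1$. So $\omega_k\ge0$, and $\omega_k\ge1$ in the following two cases.

- (α) $\varepsilon_k=1$ and $\mu_k\ge3$.
- (β) $\varepsilon_k=0$ and $z_k$ is a double point which is not a node.

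By Step 1 and Proposition 3.1, $\sum\omega_k=\delta-c+c_0\le179u$.

Take a non-nodal blow-up with $\varepsilon_k=1$ which is not of type (α). Its centre is a curve singularity $A_j$ with $j\ge2$. The curve $E_k$ meets the rest of $B_{k+1}$ at a single point $z'$, which is not a node. By (a), $z'$ is also a centre.

If $j\ge3$, then $z'$ is a triple point and $E_k$ is tangent to no other branch. Suppose the blow-up of $z'$ has $\varepsilon=0$. Then $E_k$ becomes a $(-2)$-curve disjoint from the rest of the boundary, and by Lemma 4.1 it is never blown up again. This gives $H\cdot E_k<0$ on $X$, which is impossible. So the blow-up of $z'$ is of type (α).

If $j=2$, then $z'$ is an $A_3$ point. Its blow-up is either of type (β), or is followed by one of type (α) by the case just treated.

Thus each of the $n_1$ blow-ups leads in at most two steps to one with $\omega\ge1$. A centre has at most one immediate predecessor, so $n_1\le3\sum\omega_k\le537u$.

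*Step 3.* There are at most $100u+n_1\le637u$ axes. By Lemma 4.2, every connected component of $B$ contains an axis. Hence $c\le637u$, and $\delta\le716u$ by Step 1.

The exceptional curves are linearly independent in the Néron–Severi group, and they include all thin curves. At most $\delta$ blow-ups have $\varepsilon_k=0$. Therefore
$$N\le\rho(X_0)+n_1+\delta\le1258u.$$

The nodal blow-ups contribute exactly $g$ to $\delta$. Always $\mu_k\le2\delta_k+2\varepsilon_k$, and a blow-up raises $\sum(K\cdot C)_+$ by at most $\mu_k$. So $\kappa\le27u+2(\delta-g)+2n_1$, and
$$\Phi\le27u+12\delta+2n_1\le9693u.\qquad∎$$

## 5 Proof of the linear bound

We now consider all components at once, since the two arms of an orbifold double point may lie on different components. From here on, $u,g,c,\kappa,N,\Phi$ denote the sums of these quantities over all components. Lemma 3.2 (3) and Proposition 4.1 remain valid for the sums, and
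$$u\le44\,(K_W^2+m(W)).\tag{5.1}$$

In the notation of Lemma 4.2, we call $(U_1,\dots,U_k)$ and $(U'_1,\dots,U'_{k'})$ the two *sides* of the fibre. The *weight* of $U_i$ is $\ell(U_i)-\ell(U_{i+1})$.

**Lemma 5.1.** *A side lying over a non-special point has at most $5$ curves. A non-empty side lying over a special point is an initial segment $(C_1,\dots,C_k)$ of an arm $(C_1,\dots,C_s)$. In the latter case, either $k<s$ and $E=C_{k+1}$, or the point is an orbifold double point, $k=s$ and $E\subset D$.*

*Proof.* By Lemma 4.2 (2), $1>\ell(U_1)>\dots>\ell(U_{k+1})\ge0$. The first assertion follows from (c).

The curve $U_1$ meets the rest of $B$ in one point. Over a special point it is therefore the first curve of an arm. On a T-chain, $\ell$ reaches its minimum $1/n$ at the last curve of each arm, so $k<s$ in that case. ∎

The next lemma compares the two dualities.

**Lemma 5.2.** *Let $\theta\ge0$, and let $\mathcal A$ be the set of arm curves with $\ell>\theta$. Let $\mathcal C$ be a set of components of $B$ with $\ell\ge\theta$, disjoint from $\mathcal A$. Then $\operatorname{Card}\tau^{-1}(\mathcal C)\le\Phi$. In particular:*

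1. *every curve has at most $\Phi$ preimages under $\tau$;*
2. *at most $\Phi$ thin curves are sent by $\tau$ to curves which are not arm curves.*

*Proof.* Put $T:=\sum_{C\in\mathcal A}\sigma(C)$. Apply Lemma 2.1 and (2.1) to every special point. They show that $T$ is the number of non-last curves $C_i$ of arms satisfying $\ell(C_i)-\ell(C_{i+1})>\theta$.

By Lemma 5.1, all but at most $10g$ thin curves are non-last curves of arms, and for these the weight is $\ell(C_i)-\ell(C_{i+1})$. By Lemma 4.2 (2), a thin curve sent into $\mathcal A\cup\mathcal C$ has weight strictly greater than $\theta$. Hence
$$\operatorname{Card}\tau^{-1}(\mathcal A)+\operatorname{Card}\tau^{-1}(\mathcal C)\le T+10g.$$
On the other hand $\sigma(C)\le K_X\cdot C$, so Lemma 4.2 (3) and (4.2) give
$$\operatorname{Card}\tau^{-1}(\mathcal A)\ge T-\kappa-2g.$$
Subtracting, we get $\operatorname{Card}\tau^{-1}(\mathcal C)\le\kappa+12g=\Phi$.

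For (1), take $\mathcal C=\{C\}$ and $\theta=\ell(C)$. For (2), take $\theta=0$. ∎

**Proposition 5.1.** *An arm contains at most $N+2\Phi$ thin curves.*

*Proof.* For an arm $A$, we use three numbers:

- $k(A)$, the number of its thin curves;
- $x(A)$, the number of its non-last curves which are not thin;
- $o(A)$, the number of its thin curves which $\tau$ sends into $D$.

If $k(A)>0$, the thin curves of $A$ form one side of a fibre. If the opposite side is empty, they all have the same image under $\tau$. If the opposite side lies over a non-special point, none of their images is an arm curve. In these cases, and also when $k(A)=0$, we call $A$ *terminal*. By Lemma 5.2, a terminal arm has $k(A)\le\Phi$.

Let $A$ be non-terminal. The opposite side is a non-empty initial segment $(C'_1,\dots,C'_{k'})$ of an arm $A'$, with continued fraction $[a'_1,\dots,a'_{s'}]$. Let $A^+$ be the dual arm of $A'$.

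For $j\le k'$, the curve $C'_j$ receives $a'_j-2$ curves of $A$ under $\tau$. The axis $E'$ is either in $D$ or equal to $C'_{k'+1}$. In the second case Lemma 4.2 (4) and (2.1) give
$$\beta<\ell(C'_{k'})/\ell(C'_{k'+1})\le a'_{k'+1},$$
so $E'$ receives $\beta-1\le a'_{k'+1}-2$ curves of $A$. By Lemma 2.1, $\sum(a'_j-2)$ is the number of non-last curves of $A^+$. Therefore
$$k(A)\le\sum_{j=1}^{s'}(a'_j-2)+o(A)\le k(A^+)+x(A^+)+o(A).\tag{5.2}$$

Let $C_1$ and $C_1^+$ be the first curves of $A$ and $A^+$. By Lemma 4.2 (1) and (2.1),
$$\ell(C_1)<1-\ell(C'_1)=\ell(C_1^+).$$
So the arms $A,A^+,A^{++},\dots$ are distinct, and the sequence reaches a terminal arm.

Add the inequalities (5.2) along this sequence. The numbers $x$ sum to at most $N$. The numbers $o$ sum to at most $\Phi$, by Lemma 5.2 (2). The terminal arm contributes at most $\Phi$. ∎

*Proof of Theorem 1.1.* Let $w$ be special, and let $r$ be the number of exceptional curves over $w$. At most $N$ of them are not thin, and the thin ones lie in the two arms. By Propositions 5.1 and 4.1,
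$$r\le3N+4\Phi\le43900\,u.\tag{5.3}$$
The chains displayed in §2 and Lemma 2.1 give $|w|\le3r+2$ and $\operatorname{ind}_w(K_W)=n\le2^r$.

Let $w$ be non-special. Its index is at most $6$. By Lemma 5.1, there are at most $N+10g$ exceptional curves over $w$. By Lemma 4.2 (3), (4.2) and Lemma 5.2 (2), their canonical degrees sum to at most $\Phi+\kappa+2g$. Since $-C^2\le K_X\cdot C+2$,
$$\sum(-C^2)\le\Phi+\kappa+22g+2N\le3\Phi+2N.$$
If $w$ is normal or semi log terminal, it has at most two preimages in $S$. Otherwise each preimage gives a point of coefficient $1$ in the different, because the gluing involution preserves the different ([K2], Proposition 5.12). By Lemma 3.2 (3), there are at most $27u$ preimages.

In all cases $|w|$ and $\log_2\operatorname{ind}_w(K_W)$ are at most $1.4\cdot10^5u$. The theorem follows from (5.1). ∎

**Corollary 5.1.** *The global index of $K_W$ is at most $2^{C(K_W^2+m(W))^2}$ for an absolute constant $C$.*

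*Proof.* There are at most $c\le640u$ T-points. Each orbifold double point contributes at least $1$ to the degree of the different, so there are at most $27u$ of them. By (c), the global index divides $12$ times the product of the indices of the special points. Now apply (5.3) and (5.1). ∎

## 6 The number of components of a smoothable surface

We bound $m(W)$ by writing the Euler number of the general fibre as a sum over the components of a minimal degeneration, and applying Miyaoka's inequality to each of them. This method was used for degenerations of Kodaira dimension zero by Ohno ([O], Theorem 1.1 and Corollary 1.1).

**Proposition 6.1.** *If $W$ is smoothable, then $m(W)\le12\chi(\mathcal O_W)-K_W^2$.*

*Proof.* After a finite base change, the smoothing is the relative canonical model of a $\mathbf Q$-factorial terminal family $\mathcal Y$ with the following properties ([KSB], §5; [KM], Chapter 7). The central fibre $Y_0=\sum Y_j$ is reduced, the pair $(\mathcal Y,Y_0)$ is divisorially log terminal, and $K_{\mathcal Y}$ is relatively nef. The general fibre is a smooth minimal surface with Euler number $e=12\chi(\mathcal O_W)-K_W^2$.

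The number $e$ is the integral over $Y_0$, with respect to the Euler characteristic, of the Euler number of the local Milnor fibre.

At a point on two or more components, $(\mathcal Y,Y_0)$ is locally $(\mathbf C^3,xyz=0)$ or a cyclic quotient of $(\mathbf C^3,xy=0)$ ([K+], 16.15). The Milnor fibre is then homotopy equivalent to a free finite quotient of $(\mathbf C^*)^2$ or $\mathbf C^*\times\mathbf C$, so its Euler number is $0$.

At any other point $Y_0$ has a quotient singularity. The Milnor fibre is a connected Stein surface with $b_1=0$, so its Euler number is at least $1$.

Let $D_j$ be the union of the double curves on $Y_j$. We have shown that $e\ge\sum_je(Y_j\setminus D_j)$. The pair $(Y_j,D_j)$ is divisorially log terminal and $K_{Y_j}+D_j$ is nef. The logarithmic orbifold Miyaoka inequality ([Mi]; [La], Theorem 0.1) gives
$$e(Y_j\setminus D_j)\ge e_{\rm orb}(Y_j\setminus D_j)\ge\tfrac13(K_{Y_j}+D_j)^2\ge0.$$
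The square is positive for the $m(W)$ components which are birational to components of $W$. For these, the integer $e(Y_j\setminus D_j)$ is at least $1$. ∎

**Remark 6.1.** Equality holds for a product of two stable curves all of whose components are rational with three special points.

*Proof of Corollary 1.1.* If $m(W)\ge2$, every component has non-empty conductor. A projective log canonical surface pair $(S,D)$ with $D\ne0$ reduced and $K_S+D$ ample satisfies $(K_S+D)^2\ge1/1764$ ([K1]). Hence $m(W)\le\max(1,1764K_W^2)$, and the first assertion follows from Theorem 1.1. The second follows from Theorem 1.1 and Proposition 6.1. ∎

## 7 Surfaces with large index

Fix a curve $G$ of genus $2$ and a point $o\in G$. On $G\times G$, take the boundary $\bar D=G\times\{o\}+\{o\}\times G$. Then $K_{G\times G}+\bar D\equiv3\bar D$ has square $18$.

For coprime $p,q\ge1$, let $f:S(p,q)\to G\times G$ be the weighted blow-up of $(o,o)$ with weights $(p,q)$. Let $\Gamma$ be the new curve and $D=D'+D''$ the strict transform of $\bar D$. The curves $D'$ and $D''$ are disjoint copies of $G$. The pair $(S(p,q),D)$ is purely log terminal, and
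$$K+D=f^*(K_{G\times G}+\bar D)-\Gamma\equiv3D+(3p+3q-1)\Gamma.$$
This divisor has degrees $3-1/p$, $3-1/q$ and $1/(pq)$ on $D'$, $D''$ and $\Gamma$. Every other curve meets $D\cup\Gamma$. So $K+D$ is ample, with square $18-1/(pq)$.

At $D'\cap\Gamma$ the surface is $\frac1p(q,-1)$, where the first coordinate defines $D'$. Similarly it is $\frac1q(p,-1)$ at $D''\cap\Gamma$. There are no other singular points.

Let $p_0,\dots,p_m$ be positive integers with $m\ge2$, $p_0=p_m=1$ and consecutive terms coprime. Glue the surfaces $S(p_{k-1},p_k)$, $1\le k\le m$, in a cycle. Here the curve $D''$ of each is identified with the curve $D'$ of the next by the identity of $G$. The differents agree, so the result is a stable surface $W$ ([K2], Theorem 5.13), and
$$K_W^2=18m-\sum_{k=1}^m\frac1{p_{k-1}p_k}.$$
Apart from normal crossing points, its singularities are
$$(xy=0)\subset\tfrac1{p_k}(p_{k-1},p_{k+1},-1),\qquad0<k<m,$$
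of index $p_k$. Hence $W$ is of class T if $p_k$ divides $p_{k-1}+p_{k+1}$ for $0<k<m$.

**Example 7.1.** Start from $(1,1)$ and repeatedly insert between two neighbours their sum. This preserves coprimality, the divisibility condition and the equality $\sum1/(p_{k-1}p_k)=1$. Inserting each time between the two largest terms gives
$$(1,2,1),\quad(1,2,3,1),\quad(1,2,5,3,1),\quad(1,2,5,8,3,1),\quad\dots$$
We obtain stable surfaces $W_m$ of class T with $K^2=18m-1$. Their special points have as indices the Fibonacci numbers $F_3,\dots,F_{m+1}$.

*Proof of Theorem 1.2.* The upper bounds follow from Theorem 1.1 and Corollary 5.1, since $m(W)\le\max(1,1764K_W^2)$.

For the lower bounds, take $W_m$ with $m=\lfloor(x+1)/18\rfloor$. It has a point of index $F_{m+1}$, which grows exponentially in $m$. By Lemma 2.1, the size of this point is at least $\log_2F_{m+1}$. The global index of $W_m$ is $\operatorname{lcm}(F_1,\dots,F_{m+1})$. By Matiyasevich and Guy [MG], its logarithm is asymptotic to
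$$\frac3{\pi^2}\log\Big(\frac{1+\sqrt5}2\Big)\,m^2.\qquad∎$$

**Example 7.2.** Let $q_1,\dots,q_{r-1}$ be the first terms of Sylvester's sequence $2,3,7,43,\dots$, and put $q_r:=q_1\cdots q_{r-1}$. Then $\sum1/q_i=1$ and $q_r\ge2^{2^{r-2}}$. The sequence $(1,q_1,1,q_2,\dots,1,q_r,1)$ gives a stable surface with $K^2=36r-2$ and a point of index $q_r$. The two branches at this point are of type $A_{q_r-1}$, so its size exceeds $q_r$. Thus both inequalities of Theorem 1.1 fail without the assumption that $W$ is of class T.
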